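# Rank logic captures polynomial-time linear algebra

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that fixed-point logic with rank operators (IFPR) defines a canonical form, under simultaneous similarity, for tuples of matrices over $\mathsf{GF}_p$ whose rows and columns are indexed by an unordered set. It follows that every polynomial-time linear-algebraic operator over $\mathsf{GF}_p$ is already definable in IFPR. In particular, the invertible-map equivalences are definable in IFPR, which answers a question of Dawar and Holm. We also show that IFPR expresses exactly the polynomial-time properties of a complete invariant for the invertible-map game, and we deduce an Abiteboul-Vianu theorem for rank logic. The proof is by an algorithm that reconstructs a system of subspaces from polynomially many linear systems of polynomial size, without ever choosing a vector.

## 1 Introduction

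Much of finite model theory is motivated by the question of whether some logic expresses exactly the polynomial-time (PTIME) properties of finite structures. Inflationary fixed-point logic does so in the presence of a linear order [13, 20]. Without an order, even its extension with counting (IFPC) fails, as Cai, Fürer and Immerman showed [4]. Their example encodes linear equations over a finite field, and this led Dawar, Grohe, Holm and Laubner [8] to introduce the logic IFPR, which has operators for matrix rank. Rank is only one of many things that linear algebra computes in polynomial time, and it has not been known whether adding the others gives a stronger logic.

This question goes back to Dawar and Holm [9], who defined two pebble games. The *matrix-equivalence game* characterises finite-variable rank logic, but no efficient way of finding its winner is known. The *invertible-map game* replaces equality of ranks by simultaneous similarity of tuples of matrices. It yields equivalence relations $\approx^k_{m,\Omega}$ that are decidable in polynomial time and approximate isomorphism more closely than the Weisfeiler-Lehman method. Dawar and Holm asked whether these relations are definable in IFPR, or whether they call for an operator stronger than rank.

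Dawar, Grädel and Pakusa [7] later showed that the invertible-map game characterises an infinitary logic with *all* linear-algebraic operators. Lichter [14] used the game to separate rank logic from PTIME, and Dawar, Grädel and Lichter [6] extended the separation to all such operators. These results bound both logics from above and leave the comparison between them open. Indeed, the invertible-map equivalences are described in [6] as "potentially much finer" than those of rank logic. The counting case is far better understood. There, IFPC defines a complete invariant for its own pebble game and expresses exactly the polynomial-time properties of that invariant (see Otto [16]).

In this paper we show that rank is enough. Our main result is that IFPR can turn a tuple of matrices indexed by an unordered set into a canonical, simultaneously similar tuple indexed by numbers. Hence IFPR defines *every* polynomial-time operator on tuples of matrices that is invariant under change of basis. We deduce that IFPR defines the relations $\approx^k_{m,\Omega}$ and complete invariants for them, and that it expresses exactly the polynomial-time properties of these invariants. As a further consequence, rank logic with inflationary fixed points is as expressive as rank logic with partial fixed points if and only if PTIME = PSPACE. Throughout, we use rank logic as defined by Grädel and Pakusa [11], where matrices may be indexed by bounded numbers as well as by elements.

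For *ordered* matrices much is known. Simultaneous similarity can be decided in polynomial time [5]. Canonical forms are given by Belitskii's algorithm (see Sergeichuk [19]) and, in polynomial time, by Qiao and Sun [17]. These algorithms choose bases, which a logic cannot do. In another direction, a theorem of Auslander (see Bongartz [3]) says that a module is determined by the dimensions of the spaces of homomorphisms into it. Derksen, Klep, Makam and Volčič [10] showed that two tuples that are not similar are separated by the rank of a linear pencil of polynomial size. This is enough for an infinitary logic, which can inspect all pencils. A fixed-point formula can inspect only polynomially many, and it has to find them without seeing the matrices.

Our algorithm follows Belitskii's in learning the input piece by piece, while keeping track of the endomorphism algebra of the part already learnt. The difficulty is that a subspace cannot be stored by a basis. It can only be described by a linear system, and when each new subspace is described in terms of earlier ones, these systems grow exponentially. We show that a piece of dimension $k$ inside a space of dimension $a$ can be isolated at a cost that is polynomial in the *ratio* $a/k$. We then arrange the recursion so that these ratios telescope.

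## 2 Preliminaries

All structures and fields are finite, and all vector spaces and algebras are finite-dimensional. We write $U(\mathbf A)$ for the universe of a structure $\mathbf A$. Constants hidden by $O(\cdot)$ are absolute unless stated otherwise.

### 2.1 Linear-algebraic operators

An $I\times J$ matrix over a field $F$ is a function $I\times J\to F$. The sets $I$ and $J$ need not be ordered. A tuple $(A_1,\dots,A_s)$ of $I\times I$ matrices is *simultaneously similar* to a tuple $(A'_1,\dots,A'_s)$ of $J\times J$ matrices if some invertible $J\times I$ matrix $G$ satisfies $GA_iG^{-1}=A_i'$ for all $i$. The tuple itself is always ordered, and its length may grow with the input.

As in [7], a *linear-algebraic operator* over $\mathsf{GF}_p$ is a function on tuples of square matrices over $\mathsf{GF}_p$ that is invariant under simultaneous similarity. We take its values to be binary strings. It is a *polynomial-time* operator if it can be computed in polynomial time on ordered matrices.

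### 2.2 Rank logic

The logic IFPC has element variables and number variables, the latter ranging over polynomially bounded initial segments of $\mathbb N$. For a finite non-empty set of primes $\Omega$, the logic $\mathrm{IFPR}_\Omega$ adds an operator for each $p\in\Omega$ [8, 11]. This operator takes a numerical term $\eta(\vec u,\vec v)$, where $\vec u$ and $\vec v$ are tuples of element variables and bounded number variables. It returns the rank over $\mathsf{GF}_p$ of the matrix with entries $\eta(\vec u,\vec v)$. We write $\mathrm{PFPR}_\Omega$ for the same logic with partial fixed points. A string, or other ordered object, is *definable* if its encoding as a relation on numbers is.

By the Immerman-Vardi theorem, every polynomial-time computation on a definable string is definable. The same holds for a polynomial-time oracle machine whenever the answer to a query is definable from that query, since a fixed point can build the table of the computation one row at a time. Solvability of a definable linear system over $\mathsf{GF}_p$ is expressed by comparing two ranks.

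### 2.3 The invertible-map game

Let $2m\le k$. The $(k,m,\Omega)$-invertible-map game [9] is played with $k$ pairs of pebbles on structures $\mathbf A$ and $\mathbf B$. Spoiler wins at once if their sizes differ. Otherwise, a round has three steps.

1. Spoiler names a prime $p\in\Omega$ and lifts $2m$ pairs of pebbles.
2. Duplicator partitions $U(\mathbf A)^m\times U(\mathbf A)^m$ and $U(\mathbf B)^m\times U(\mathbf B)^m$ and matches the blocks. The two resulting tuples of characteristic matrices must be simultaneously similar over $\mathsf{GF}_p$.
3. Spoiler puts the lifted pebbles on tuples of his choice from a matched pair of blocks.

We write $\approx^k_{m,\Omega}$ for the relation that holds between two starting positions when Duplicator can maintain a partial isomorphism forever. In the matrix-equivalence game, step 2 asks only that corresponding linear combinations of the characteristic matrices have equal rank. The resulting relation is written $\equiv^R_{k,m,\Omega}$.

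Let $\alpha$ be a class of structures with a distinguished $k$-tuple, and let $\vec j$ list $2m$ distinct indices from $[k]$. The *extension matrix* $\mathrm{extmat}^\alpha_{\vec j}(\mathbf A,\vec a)$ is the $U(\mathbf A)^m\times U(\mathbf A)^m$ characteristic matrix of those $2m$-tuples that give a member of $\alpha$ when substituted into $\vec a$ at $\vec j$. We use the following result from Section 4.3 of [9].

**Proposition 2.1** (Dawar and Holm). *Let $\sim_0$ be equality of atomic types of $k$-tuples. Let $(\mathbf A,\vec a)\sim_{i+1}(\mathbf B,\vec b)$ if they are $\sim_i$-equivalent and, for all $p\in\Omega$ and all $\vec j$, their tuples of extension matrices, indexed by the classes of $\sim_i$, are simultaneously similar over $\mathsf{GF}_p$. Then on $k$-tuples $\approx^k_{m,\Omega}$ is the intersection of the equivalence relations $\sim_i$.*

### 2.4 Systems of subspaces

A *system* $\mathcal K=(V;K_1,\dots,K_r)$ is a vector space over a field $F$ with a list of subspaces. Its endomorphism algebra $E$ consists of the linear maps of $V$ that send each $K_j$ into itself. A subspace of $V$ is *invariant* if it is an $E$-submodule. A *model* of $\mathcal K$ is an isomorphic system on $F^n$, given by explicit bases.

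We need some standard facts about modules. If $S$ is a simple $E$-module, then $F_S:=\mathrm{End}_E(S)$ is a field. We call $d=[F_S:F]$ the *degree* of $S$ and $k=\dim_{F_S}S$ its *width*. There is a primitive idempotent $e\in E$, which we call an *idempotent of $S$*, that annihilates all other simple modules and has $\dim eS=d$. Writing $[M:S]$ for the multiplicity of $S$ as a composition factor of $M$, we get

$$\dim eM=d\cdot[M:S]\le (\dim M)/k. \tag{1}$$

If $d=1$, then $E$ induces every linear map of $S$. After extending scalars to $F_S$, the module $S$ becomes a direct sum of $d$ non-isomorphic simple modules of degree $1$ and width $k$. Each of them has multiplicity $[M:S]$ in the extension of $M$. Finally, any invertible map of $M$ that is induced by an element of $E$ is induced by a unit of $E$.

For invariant subspaces $T'\subseteq T$ we put

$$c_S(T',T):=\{v\in T\mid eEv\subseteq T'\}.$$

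This is the largest invariant $U$ with $T'\subseteq U\subseteq T$ and $[U/T':S]=0$. Every simple submodule of $T/c_S(T',T)$ is therefore isomorphic to $S$.

**Proposition 2.2** (Rónyai [18]; Chistov, Ivanyos and Karpinski [5]). *For explicitly given algebras and modules over a finite field of characteristic $p$, the following can be computed deterministically in time polynomial in $p$ and the size of the input: radicals, primitive idempotents, simple submodules and their endomorphism fields, decompositions into indecomposable summands, and an isomorphism between two modules when one exists.*

This applies to models, since a system is a representation of a star-shaped quiver.

## 3 Canonical forms in rank logic

Our main result is the following theorem. In this section we reduce it to a statement about an oracle algorithm, which is proved in Section 4.

**Theorem 3.1.** *For every prime $p$ there is a map $\mathrm{can}_p$ that sends each tuple $\vec A$ of $I\times I$ matrices over $\mathsf{GF}_p$ to a tuple of matrices indexed by $\{1,\dots,|I|\}$, such that:*

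1. *$\mathrm{can}_p(\vec A)$ is simultaneously similar to $\vec A$;*
2. *simultaneously similar tuples have the same image; and*
3. *if $\vec A$ is defined by a term of $\mathrm{IFPR}_\Omega$ with $p\in\Omega$, possibly with free variables, then so is $\mathrm{can}_p(\vec A)$.*

**Corollary 3.2.** *The extension of IFPC by all polynomial-time linear-algebraic operators over the fields $\mathsf{GF}_p$, for $p\in\Omega$, has the same expressive power as $\mathrm{IFPR}_\Omega$.*

*Proof.* Rank is such an operator, once a rectangular matrix is padded with zeroes to a square one. Conversely, any such operator $f$ satisfies $f(\vec A)=f(\mathrm{can}_p(\vec A))$, and the right-hand side is a polynomial-time function of a definable string. □

For example, IFPR can decide whether the module given by $\vec A$ is indecomposable. It can also find the dimension of a subspace obtained by polynomially many steps of sum, intersection, image and preimage.

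### 3.1 Descriptions and queries

Fix $I\times I$ matrices $B_1,\dots,B_s$ over $\mathsf{GF}_p$. Let $F$ be an extension of $\mathsf{GF}_p$, given by structure constants, and let $V=F^I$ and $n=|I|$.

A *description of size $t\ge1$* is a system of at most $t$ homogeneous linear equations in at most $t$ unknowns that range over $V$. Each coefficient is a formal $F$-linear combination of the identity and the $B_i$. Some $j$ of the unknowns are distinguished, and their possible values form the subspace of $V^j$ that is *described*. Note that a description is an ordered object, which makes no mention of the elements of $I$.

**Lemma 3.3.** *If subspaces of $V$ have descriptions of sizes $t_1,\dots,t_h$, then their sum and their intersection have descriptions of size $t_1+\dots+t_h+O(h)$. If $K\subseteq V$ has a description of size $t$, then its annihilator $K^\perp\subseteq V^*$ has a description of size $t+1$ in terms of the transposed matrices.*

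*Proof.* For the first statement, take disjoint copies of the descriptions and add up, or equate, their distinguished unknowns. For the second, write $K=\pi(\ker L)$, where $L$ is the matrix of the system and $\pi$ is a coordinate projection. Then $y\in K^\perp$ if and only if $y\pi=zL$ for some tuple $z$ of at most $t$ functionals. □

Our algorithm sees the matrices only through two kinds of query.

- A *dimension query* gives a description and asks for the dimension of the subspace described.
- A *coefficient query* gives descriptions of $K\subseteq V^j$ and $K'\subseteq V$. It asks for the space of all $c\in F^j$ such that $\sum_i c_iv_i\in K'$ for every $(v_1,\dots,v_j)\in K$. The answer is the reduced echelon basis of this space over $\mathsf{GF}_p$.

Queries may use any extension $F$, and they may refer either to the matrices $B_i$ or to their transposes.

**Lemma 3.4.** *The answer to a query depends only on the simultaneous similarity class of $\vec B$. It is definable in $\mathrm{IFPR}_{\{p\}}$ from $\vec B$ and the query.*

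*Proof.* A similarity matrix, or its inverse transpose, carries each described subspace to the corresponding one. This gives the first statement.

A linear system over $F$ becomes a linear system over $\mathsf{GF}_p$ when each scalar is replaced by the matrix of multiplication by it. We can therefore define ranks and solvability over $F$. The matrix $L$ of a description is definable, with rows and columns indexed by pairs of a number and an element of $I$. A dimension query is answered by $\dim\pi(\ker L)=\dim\ker L-\dim(\ker L\cap\ker\pi)$.

For a coefficient query, let $K=\pi(\ker L)$ and $K'=\pi'(\ker L')$, and view $c$ as a map $V^j\to V$. Then $c(K)\subseteq K'$ if and only if there is a linear map $Y$ such that both $L'Y$ and $\pi'Y-c\pi$ vanish on $\ker L$. Equivalently, there are matrices $Y$, $Z$ and $Z'$ with

$$L'Y=ZL\qquad\text{and}\qquad \pi'Y-c\pi=Z'L.$$

This is a definable linear system in $c$ and the entries of $Y$, $Z$ and $Z'$. So we can test whether given values for an initial segment of the $\mathsf{GF}_p$-coordinates of $c$ extend to a solution. These coordinates are ordered. For each of them, polynomially many tests find a solution $c$ whose first non-zero entry lies there, if one exists. The vectors found form a basis. □

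### 3.2 Reduction to an oracle algorithm

**Theorem 3.5.** *There is a deterministic algorithm that, given $p$, $n$, $s$ and access to queries about $B_1,\dots,B_s$, outputs a model of the system $(\mathsf{GF}_p^I;\mathrm{im}\,B_1,\dots,\mathrm{im}\,B_s)$ in time polynomial in $p$, $n$ and $s$.*

*Proof of Theorem 3.1 from Theorem 3.5.* Let the matrices $A_i$ act on $W$. On $W\oplus W$, consider the maps that send $(u,v)$ to $(u,0)$, to $(0,v)$, to $(u,u)$ and, for each $i$, to $(u,A_iu)$. Apply Theorem 3.5 to these maps. In the resulting model, the first two subspaces are complementary and the third identifies one with the other. The remaining subspaces are then the graphs of a tuple of maps that is simultaneously similar to $\vec A$. Let $\mathrm{can}_p(\vec A)$ consist of their matrices in the given basis of the first subspace.

The algorithm is deterministic, so by Lemma 3.4 its output depends only on the similarity class of $\vec A$. It is definable by the same lemma and the remarks of Section 2.2. □

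*Remark.* Dimension queries alone would not suffice, even for one matrix. Among $n\times n$ matrices with irreducible characteristic polynomial, a dimension query of size $t$ has the same answer for all but $O(t)$ of the exponentially many polynomials. The reason is that the rank of a pencil drops only at the roots of a fixed non-zero minor.

## 4 Learning a system of subspaces

In this section we prove Theorem 3.5. The algorithm adds one subspace at a time to a system for which it already has a model. We first show how a model provides short descriptions of invariant subspaces. We then isolate three situations in which a new subspace can be placed directly, and reduce the general case to these.

### 4.1 Short descriptions of invariant subspaces

A *context* is a system $\mathcal K=(V;K_1,\dots,K_r)$ together with a model and a description, of size $t_j$, of each $K_j$. We write $E$ for its endomorphism algebra.

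A *position* of a subspace $K\subseteq V$ is its image under some isomorphism from $\mathcal K$ to the model. To find a position of $K$ is thus to extend the model to one of $(\mathcal K,K)$. Units of the endomorphism algebra of the model carry positions of $K$ to positions of $K$, and an invariant subspace has only one position. In proofs we identify $\mathcal K$ with its model along a fixed isomorphism. The algorithm does not know this isomorphism, and it computes only in the model.

Let $\underline K_j\subseteq K_j\subseteq\overline K_j$ be the closest subspaces to $K_j$, below and above, that are invariant in the shorter system $(V;K_1,\dots,K_{j-1})$. They can be computed in the model. The *spread* of $K_j$ is $a_j:=\dim(\overline K_j/\underline K_j)$, and the *load* of the context is

$$\Lambda:=n+\sum_{j=1}^r a_jt_j.$$

Extending scalars does not change the load. The *dual* context $(V^*;K_1^\perp,\dots,K_r^\perp)$ has the same spreads, so by Lemma 3.3 its load is at most $2\Lambda$.

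The descriptions in the next two lemmas are all computable from the given data in polynomial time.

**Lemma 4.1.** *Let $S$ be a simple $E$-module of width $k$, with idempotent $e$.*

1. *For $x\in eV$, the subspace $Ex$ has a description of size $O(\Lambda/k)$.*
2. *Let $T'\subseteq T$ be invariant, with $\dim(T/T')\le a$, and let $T$ have a description of size $t$. Then $c_S(T',T)$ has a description of size $t+O(a\Lambda/k^2)$.*

*Proof.* The space $Ex$ consists of the vectors $f(x)$, where $f:eV\to V$ is linear and $fe\in E$. We take as unknowns the values of $f$ on a basis of $eV$. By (1) there are at most $n/k$ of them. For each $j$, choose vectors $u\in eK_j$ that form a basis of $eK_j$ modulo $e\underline K_j$. By (1) there are at most $a_j/k$ of these. For each such $u$ we express $f(u)\in K_j$ with one copy of the description of $K_j$. The total size is $O(\Lambda/k)$.

These conditions are clearly necessary for $fe\in E$. We show by induction on $j$ that they make $fe$ preserve $K_j$. If $fe$ preserves $K_1,\dots,K_{j-1}$, then it preserves $\underline K_j$, so $f(e\underline K_j)\subseteq K_j$. Together with the conditions on the vectors $u$, this gives $f(eK_j)\subseteq K_j$.

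For the second part, choose functionals $\xi_1,\dots,\xi_h$ on $V$, with $\xi_i=\xi_ie$, whose common kernel in $eT$ is $eT'$. By (1) we can take $h\le a/k$. Then

$$c_S(T',T)=T\cap\bigcap_{i=1}^h(\xi_iE)^\perp.$$

The first part, applied to the dual context, describes each $\xi_iE$ in size $O(\Lambda/k)$. Now use Lemma 3.3. □

**Lemma 4.2.** *Let $K^-\subset K^+$ be invariant subspaces with $\dim(K^+/K^-)=a$. Suppose that both have descriptions of size at most $\mu$ and that $\Lambda\le a\mu$. Then there is a composition series $K^-=N_0\subset\dots\subset N_\ell=K^+$ such that, whenever $N_i/N_{i-1}$ has width $k$, both $N_{i-1}$ and $N_i$ have descriptions of size $O((a/k)^3\mu)$.*

*Proof.* We refine the chain $K^-\subset K^+$, marking one simple quotient at each step. Among the composition factors of all unmarked quotients, take one of greatest width $k$. Call it $S$, and suppose that it occurs in the unmarked quotient $T/T'$. Let $U=c_S(T',T)$, and choose $x\in eT$ generating a simple submodule of $T/U$. This submodule is isomorphic to $S$. Insert $U$ and $U+Ex$ into the chain and mark the quotient between them.

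By Lemma 4.1, this step increases the greatest size of a description in the chain by $O(a\Lambda/k^2)=O((a/k)^2\mu)$. The widths chosen never increase. So up to and including a step of width $k$ there are at most $a/k$ steps, and each of them adds at most this amount. □

### 4.2 Placing a subspace directly

The three lemmas of this subsection correspond to the three kinds of step in Belitskii's algorithm [19], in which a block is reduced by equivalence, cleared by additions, or reduced by similarity.

**Lemma 4.3.** *Let $M$ be an $E$-module with a simple submodule $S$ of degree $1$ such that $[M:S]=1$. Let $U$ be the largest submodule with $[U:S]=0$. Then a subspace $P\subseteq M$ is determined, up to units of $E$, by $P+S$, $P\cap U$ and $\dim P$. Given these data, a subspace that has them can be found in polynomial time.*

*Proof.* The ideal $EeE$ maps $M$ into $S$, and the common kernel of its elements is $U$. The maps it induces are closed under composition on the left with all linear maps of $S$. Hence it induces every linear map $M\to S$ that vanishes on $U$.

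Let $P'$ have the same data as $P$. Both project onto $(P+S)/S$, with kernels of equal dimension, and the projection is injective on $P\cap U$ because $U\cap S=0$. So there is a linear bijection $g:P\to P'$ that is the identity on $P\cap U$ and the identity modulo $S$. Extend it by the identity on $U$ to a bijection $P+U\to P'+U$. This maps $(P+U)\cap S$ onto $(P'+U)\cap S$. We can therefore extend it by a linear automorphism of $S$ to $P+U+S$, and then by the identity on a complement to all of $M$. Now $g-1$ maps $M$ into $S$ and vanishes on $U$, so $g$ is induced by a unit of $E$.

To find a subspace, put $P_0=P\cap U$ and $P_1=P+S$. Write $P_1\cap U=P_0\oplus C$ and $P_1=(P_1\cap U)\oplus S\oplus C'$. The data determine $\dim(P\cap S)$, and we choose $S_0\subseteq S$ of that dimension. Since $C$ embeds in $P_1/P$, there is a linear map $\varphi:C\to S$ that is injective modulo $S_0$. The subspace $P_0+(1+\varphi)C+S_0+C'$ has the required data. □

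**Lemma 4.4.** *Let $S$ be a simple module of degree $1$, with idempotent $e$. Let $M$ be generated by $eM$, with $[M:S]=2$, and suppose that every simple submodule of $M$ is isomorphic to $S$. Then either $M\cong S\oplus S$, or $M$ has submodules $Z\subseteq R$ with $Z\cong S\cong M/R$ such that any subspace $P\subseteq M$ is determined, up to units of $E$, by $P+Z$ and $P\cap R$. Given these data, a subspace that has them can be found in polynomial time.*

*Proof.* If $M$ has two distinct simple submodules, then their sum contains $eM$ and so $M\cong S\oplus S$. Otherwise let $Z$ be the only simple submodule, and let $R$ be a maximal submodule. Then $R\neq0$, so $Z\subseteq R$. Also $M/R\cong S$, since $eM$ generates $M$.

Choose a basis $x,y$ of $eM$ with $x\in Z$ and $y\notin R$. The submodule $Ey$ contains $Z$, so $ry=x$ for some $r\in eEe$. This element annihilates $M/R$, and hence also the isomorphic module $Z$. As $eR$ is spanned by $x$, it follows that $r$ induces a non-zero map $M/R\to Z$. Since $E$ induces all linear maps of $Z$ and all linear maps of $M/R$, the ideal $ErE$ induces every linear map $M\to Z$ that vanishes on $R$.

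Let $P'$ have the same data as $P$. Then $P\cap Z=P'\cap Z$, so $\dim P=\dim P'$. Write $P=(P\cap R)\oplus C$. There is a linear map $z:C\to Z$ with $(1+z)C\subseteq P'$. As $C\cap R=0$, it extends to a map $M\to Z$ that vanishes on $R$. Then $1+z$ is invertible, is induced by $E$, and carries $P$ to $P'$.

To find a subspace, add to $P\cap R$ a complement of $(P\cap R)+Z$ in $P+Z$. □

When $M\cong S\oplus S$, a subspace of $M$ is a *linear relation* on $S$, and the units of $E$ act on such relations by arbitrary changes of basis in $S$. This is the only place where coefficient queries are needed.

**Lemma 4.5.** *Given descriptions of subspaces $W'\subseteq W\subseteq V$ and of a subspace $Q$ with $W'\oplus W'\subseteq Q\subseteq W\oplus W$, we can compute in polynomial time, using queries, an explicit linear relation isomorphic to the one that $Q$ induces on $W/W'$.*

*Proof.* Let $k=\dim(W/W')$. We work modulo $W'$ and use Kronecker's classification of pencils [2, Section VIII.7]. By this classification, a linear relation is a direct sum of indecomposable relations of the following kinds.

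- The graph of the companion matrix of a power of a monic irreducible polynomial $f$ with $f(0)\ne0$.
- A *shift* on a basis $b_1,\dots,b_j$. It is spanned by the pairs $(b_i,b_{i+1})$ together with neither, one or both of the *ends* $(0,b_1)$ and $(b_j,0)$.

We first find the polynomials $f$ that occur. A *path* is a sequence of vectors whose consecutive pairs lie in the relation. Let $D$ consist of the tuples $(v_0,\dots,v_k)$ that extend to a path $v_{-k},\dots,v_{2k}$. Let $D_0$ consist of the vectors $v_0$ that lie on a path $v_{-k},\dots,v_k$ with $v_{-k}=v_k=0$. The preimages of both spaces have descriptions of polynomial size, and both constructions commute with direct sums.

For a shift that lacks an end, $D=0$. For a shift with both ends, $D_0$ is the whole space. For the graph of an invertible map $G$, we have $D_0=0$, and $D$ consists of the tuples $(v,Gv,\dots,G^kv)$. A coefficient query for $D$ and $D_0$ therefore returns the polynomials of degree at most $k$ that annihilate all summands of the first kind. We factor the non-zero one of least degree by Berlekamp's algorithm.

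We now have a list $X_1,\dots,X_h$ of polynomially many indecomposable relations that includes all summands. It consists of the shifts, and the graphs for powers of the factors found, of dimension at most $k$. A homomorphism from $X_i$ to our relation is a tuple of vectors of $W/W'$ subject to one condition for each basis pair of $X_i$. Dimension queries thus give the dimension of the space of these homomorphisms. This dimension equals $\sum_j m_j\dim\mathrm{Hom}(X_i,X_j)$, where $m_j$ is the multiplicity of $X_j$.

It remains to note that the matrix $(\dim\mathrm{Hom}(X_i,X_j))_{i,j}$ is non-singular over $\mathbb Q$. List first the shifts with no end, by increasing dimension. Follow them by one family for each $f$ and one family for each single end, and then by the shifts with both ends, by decreasing dimension. In this order the matrix is block triangular [2, Section VIII.7]. Each shift with no end or both ends gives a diagonal entry $1$. Each family gives a positive multiple of the non-singular matrix $(\min(i,j))_{i,j}$. So we can solve for the $m_j$. □

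### 4.3 The recursion

A *task* consists of a context and subspaces $K^-\subseteq K\subseteq K^+$, all three with descriptions. The *bounds* $K^-$ and $K^+$ are invariant and their positions are given. To *solve* the task is to find a position of $K$. We write

$$\kappa=\dim(K/K^-),\qquad\lambda=\dim(K^+/K),\qquad a=\kappa+\lambda.$$

These numbers are found by dimension queries. We call $\kappa\lambda$ the *area* of the task. If the area is zero, then $K$ is one of the bounds and there is nothing to do. Otherwise, the *level* $\mu$ of the task is the maximum of $\Lambda/a$ and the sizes of the three descriptions.

By passing to the dual context and taking annihilators, which at most doubles the level, we may assume that $\kappa\le\lambda$. Thus $a\le2\lambda$. Call a composition factor of $K^+/K^-$ *large* if its width exceeds $\frac9{10}\lambda$, and *small* otherwise.

The task is solved by a sequence of subtasks. We write $[J;\ L^-\subseteq L\subseteq L^+]$ for the subtask that asks for a position of $L$, with the bounds shown, in the context extended by one subspace $J$ whose position has already been found. Its solution places $J$ and $L$ simultaneously. We write $\kappa'$, $\lambda'$ and $a'$ for the parameters of a subtask.

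**Case 1: no large factor occurs more than once.** Take the composition series $N_0\subset\dots\subset N_\ell$ of Lemma 4.2. We find positions of

$$K^+=K+N_\ell,\quad K+N_{\ell-1},\quad\dots,\quad K+N_0=K$$

in turn. Consider the passage from $K+N_i$ to $K+N_{i-1}$, where $N_i/N_{i-1}$ has width $k$ and degree $d$.

Extend scalars to the endomorphism field of this factor, so that it splits into $d$ simple modules of degree $1$. Refine $N_{i-1}\subset N_i$ accordingly, by adding one subspace $Ex$ for each summand. Since $d\le a/k$, Lemma 4.1 shows that all subspaces of the refinement have descriptions of size $O((a/k)^3\mu)$. Let $T'\subset T$ be consecutive in the refinement, with $S=T/T'$, and suppose that a position of $K+T$ is known. We find one of $K+T'$ as follows.

- If $S$ is small, solve
$$[K+T;\ \ T'\subseteq K+T'\subseteq K+T].\tag{2}$$
Here $\kappa'\le\kappa$ and $\lambda'\le k\le\frac9{10}\lambda$.

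- If $S$ is large, let $U=c_S(T',K^+)$, which has a description of size $O(\mu)$ by Lemma 4.1. Solve
$$[K+T;\ \ T'\subseteq (K+T')\cap U\subseteq (K+T)\cap U].\tag{3}$$
Then query $\dim(K+T')$ and apply Lemma 4.3 to $M=K^+/T'$ and $P=(K+T')/T'$. Since $U\cap T=T'$, the quotient of the bounds in (3) embeds in $(K+T)/T$. So $a'\le\kappa$, and the area of (3) is at most $\kappa^2/4$.

After $d$ such steps we have a model of $(\mathcal K,K+N_{i-1})$ over the extension field. Viewed over $F$, it is isomorphic to the direct sum of $d$ copies of $(\mathcal K,K+N_{i-1})$. We decompose it into indecomposables and divide each multiplicity by $d$. By the Krull-Schmidt theorem, the result is a model over $F$. An isomorphism from its first $r$ subspaces to the given model of $\mathcal K$ then yields a position of $K+N_{i-1}$, and we continue over $F$.

**Case 2: a large factor $S$, of width $k$, occurs at least twice.** Since $a\le2\lambda<3k$, the factor has degree $1$ and occurs exactly twice. Moreover,

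$$\kappa>\tfrac45\lambda,\qquad a-2k<\tfrac15\lambda,\qquad a-k<\tfrac{11}{10}\lambda.$$

Let $e$ be an idempotent of $S$, and put

$$U=K^-+EeK^+,\qquad U'=c_S(K^-,U),\qquad K_0=(K\cap U)+U'.$$

The module $M=U/U'$ satisfies the hypotheses of Lemma 4.4. It contains both copies of $S$, so $\dim(K^+/U)$ and $\dim(U'/K^-)$ are less than $\frac15\lambda$. The space $U$ is the sum of $K^-$ and two subspaces $Ex$ with $x\in eV$. As $\Lambda/k\le3\mu$, Lemma 4.1 gives descriptions of size $O(\mu)$ for $U$, $U'$ and $K_0$, and likewise for all subspaces introduced below. We first find a position of $K_0$.

- Suppose that $M\cong S\oplus S$. Choose $x_1,x_2\in eU$ representing $(x,0)$ and $(0,x)$, where $x$ spans $eS$. Then $W_1=U'+Ex_1$, $W_2=U'+Ex_2$ and $W_3=U'+E(x_1+x_2)$ represent the two summands and the diagonal. The subspace
$$Q=\{(u,v)\in W_1\oplus W_1\mid v+w\in W_3\text{ and }u+w\in K_0\text{ for some }w\in W_2\}$$
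induces on $W_1/U'\cong S$ the relation $K_0/U'$. Lemma 4.5 finds this relation up to a change of basis in $S$. Every such change is induced by a unit of $E$, so we obtain a position of $K_0$.

- Otherwise, let $Z\subseteq R$ be the preimages in $U$ of the submodules given by Lemma 4.4. Thus $Z=U'+Ex$ for some $x\in eV$, and $R=c_S(Z,U)$. Solve the following two subtasks, the first in the unextended context:
$$[\,;\ Z\subseteq K_0+Z\subseteq U],\qquad[K_0+Z;\ \ U'\subseteq K_0\cap R\subseteq R].\tag{4}$$
Lemma 4.4 then gives a position of $K_0$. Both subtasks have $a'\le a-k<\frac{11}{10}\lambda$. So each has area less than $\frac25\kappa\lambda$ and satisfies $\min(\kappa',\lambda')\le\kappa$.

Finally, we solve

$$[K_0;\ \ K^-\subseteq K\cap U\subseteq K_0],\qquad[K\cap U;\ \ K\cap U\subseteq K\subseteq K^+].\tag{5}$$

The first has $\kappa'\le\kappa$ and $\lambda'\le\dim(U'/K^-)<\frac15\lambda$. The second has $\kappa'\le\dim(K^+/U)<\frac14\kappa$ and $\lambda'=\lambda$, and its solution is a position of $K$.

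In each of (2)–(5), a bound is an invariant subspace of the original context, the subspace just added to it, or an intersection of these. So the bounds are invariant in the extended context and their positions are known, as a task requires.

### 4.4 Complexity of the recursion

The next lemma says that any growth in the level or in the field is paid for by a fall in the area.

**Lemma 4.6.** *A task of positive area has at most $\max(a,4)$ subtasks, and their areas add up to at most $2\kappa\lambda$. For a subtask of positive area, let $\rho=\kappa\lambda/(\kappa'\lambda')$. Then $\rho\ge\frac{10}9$, the level of the subtask is $O(\rho^4\mu)$, and its field has degree at most $3\rho$ over $F$.*

*Proof.* In Case 1, a subtask for a factor of width $k$ has area at most $\kappa k$. Over all subtasks these widths add up to $a\le2\lambda$. In Case 2 there are at most four subtasks, each of area less than $\frac25\kappa\lambda$. This proves the first statement. The estimates given with (2)–(5) also show that $\rho\ge\frac{10}9$ and $\min(\kappa',\lambda')\le\kappa$ for every subtask. The latter gives $a'\ge\kappa'\lambda'/\kappa=\lambda/\rho$, and so

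$$a/a'\le2\rho.$$

Let $k$ be the width of the factor for which the subtask was created. If the factor is small, then $\rho\ge\lambda/k\ge a/(2k)$. If it is large, then $a/k<3$. In both cases

$$a/k\le3\rho.$$

This bounds the degree $d\le a/k$ of the field extension. It also shows that all new descriptions in the subtask have size $O(\rho^3\mu)$. The subspace added to the context lies between $K^-$ and $K^+$, so its spread is at most $a$. The new load is therefore at most $\Lambda+a\cdot O(\rho^3\mu)=O(a\rho^3\mu)$. Dividing by $a'$ gives the bound on the level. □

*Proof of Theorem 3.5.* For $i=1,\dots,s$, solve the task with context $(V;\mathrm{im}\,B_1,\dots,\mathrm{im}\,B_{i-1})$, subspace $\mathrm{im}\,B_i$ and bounds $0$ and $V$. This task has area at most $n^2$ and level $O(s)$.

Along any branch of the recursion, the product of the ratios $\rho$ is at most $n^2$. By Lemma 4.6, the depth is therefore $O(\log n)$, every level is at most $s\cdot n^{O(1)}$, and every field has degree $n^{O(1)}$ over $\mathsf{GF}_p$. The total area of the tasks at depth $h$ is at most $2^hn^2$. So there are $n^{O(1)}$ tasks of positive area, and hence $n^{O(1)}$ tasks in all.

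Apart from its recursive calls, a task constructs polynomially many descriptions of polynomial size, asks polynomially many queries, and performs linear algebra and the computations of Proposition 2.2 on explicit modules of polynomial size. The total time is thus polynomial in $p$, $n$ and $s$. □

## 5 Application to the invertible-map game

With Theorem 3.1, we can treat the invertible-map game in the way that Otto [16] treats the counting game. Canonical forms of matrix tuples take the place of cardinalities.

**Theorem 5.1.** *Fix a vocabulary and parameters $k$, $m$ and $\Omega$. In $\mathrm{IFPR}_\Omega$ one can define, on every structure $\mathbf A$, a string $\mathcal I^k_{m,\Omega}(\mathbf A)$ and a colouring $c^{\mathbf A}$ of $k$-tuples by numbers, such that:*

1. *$\mathbf A\approx^k_{m,\Omega}\mathbf B$ if and only if $\mathcal I^k_{m,\Omega}(\mathbf A)=\mathcal I^k_{m,\Omega}(\mathbf B)$; and*
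2. *$(\mathbf A,\vec a)\approx^k_{m,\Omega}(\mathbf B,\vec b)$ if and only if, in addition, $c^{\mathbf A}(\vec a)=c^{\mathbf B}(\vec b)$.*

*In particular, the relation $\approx^k_{m,\Omega}$ and a linear order on its classes are definable in $\mathrm{IFPR}_\Omega$.*

*Proof.* Let $n=|U(\mathbf A)|$. In round $0$, label each $k$-tuple by its atomic type. After each round, sort the labels that occur and colour each tuple by the place of its label in the list. In round $i+1$, the label of $\vec a$ consists of its previous colour followed by the canonical forms

$$\mathrm{can}_p\big(\mathrm{extmat}^{\alpha_1}_{\vec j}(\mathbf A,\vec a),\dots,\mathrm{extmat}^{\alpha_t}_{\vec j}(\mathbf A,\vec a)\big)$$

for all $p\in\Omega$ and all $\vec j$, where $\alpha_1,\dots,\alpha_t$ are the colour classes of round $i$. Stop after round $2n^k$. Let $c^{\mathbf A}$ be the last colouring, and let $\mathcal I^k_{m,\Omega}(\mathbf A)$ consist of $n$ and the sorted lists of all rounds. By Theorem 3.1, used with $\vec a$ as free variables, this process can be carried out by an inflationary fixed point.

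Suppose that $\mathbf A$ and $\mathbf B$ have the same size and the same lists in all rounds before round $i$. By induction, using parts 1 and 2 of Theorem 3.1, two tuples from these structures have the same label in round $i$ exactly when they are $\sim_i$-equivalent.

If Duplicator wins from some position, then every $k$-tuple of either structure is $\approx^k_{m,\Omega}$-equivalent to one of the other, because Spoiler can move the pebbles onto any tuple he likes. So the lists agree in every round.

Conversely, suppose that all the lists agree. There are $2n^k$ tuples in the two structures together, so the relations $\sim_i$ have stabilised on them before the last round. By Proposition 2.1, tuples have the same final colour if and only if they are $\approx^k_{m,\Omega}$-equivalent. In particular some pair of tuples is equivalent, and Duplicator wins from the empty position by playing as if the pebbles started there. □

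The invariant contains everything that rank logic can find out about a structure.

**Theorem 5.2.** *A class of structures is definable in $\mathrm{IFPR}_\Omega$ if and only if, for some $k$ and $m$, membership of $\mathbf A$ can be decided in polynomial time from $\mathcal I^k_{m,\Omega}(\mathbf A)$. The same holds for $\mathrm{PFPR}_\Omega$ and polynomial space. Given a sentence, $k$ and $m$ can be chosen to depend only on its number of element variables.*

*Proof.* The "if" direction follows from Theorem 5.1, since the two logics define all polynomial-time and all polynomial-space computations on strings, respectively.

For the converse, take a sentence with $h$ element variables. Using equalities and spare variables, we arrange that each fixed-point variable is always applied to the same tuple of distinct element variables. We express quantification and counting over elements by ranks of diagonal matrices. By adding dummy variables, which only repeat rows and columns, we make every rank operator bind exactly $m$ element variables for its rows and $m$ others for its columns. The result has $k$ element variables, where $k$ and $m$ depend only on $h$.

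We show by induction that the value of each subformula or term depends only on its number variables and on the colour $c^{\mathbf A}(\vec a)$ of the assignment. At the same time we compute a table of these values from the invariant. The atomic type of a colour is read off by tracing its label back to round $0$. Boolean and arithmetical operations are immediate, and fixed points are iterated on the tables.

Consider a rank operator that binds the element variables with indices $\vec j$. By the induction hypothesis, its matrix has the form

$$\sum_\alpha \mathrm{extmat}^\alpha_{\vec j}(\mathbf A,\vec a)\otimes T_\alpha,$$

where $\alpha$ ranges over the colours and each $T_\alpha$ is a known matrix indexed by numbers. A simultaneous similarity applied to the extension matrices does not change the rank of this sum. The colourings of the last two rounds coincide, so the canonical form of these extension matrices appears in the last label of $\vec a$. We compute the rank from it.

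All tables have polynomial size. The evaluation therefore takes polynomial time for inflationary fixed points and polynomial space for partial ones. □

We obtain the analogue for rank logic of the theorem of Abiteboul and Vianu [1].

**Corollary 5.3.** *For each $\Omega$, the logics $\mathrm{IFPR}_\Omega$ and $\mathrm{PFPR}_\Omega$ define the same classes of finite structures if and only if PTIME = PSPACE.*

*Proof.* One direction is immediate from Theorem 5.2. For the other, restrict attention to ordered structures. □

Finally, we compare the two games. The matrix-equivalence game has no number sort, so we supply one. Let $\mathbf A^+$ be the disjoint union of $\mathbf A$ with a linear order on $|U(\mathbf A)|+1$ new elements.

**Corollary 5.4.** *For each vocabulary and all $k$, $m$ and $\Omega$, there are $k'$, $m'$, $k''$ and $m''$ such that*

$$\mathbf A^+\equiv^R_{k',m',\Omega}\mathbf B^+\ \Rightarrow\ \mathbf A\approx^k_{m,\Omega}\mathbf B\qquad\text{and}\qquad\mathbf A\approx^{k''}_{m'',\Omega}\mathbf B\ \Rightarrow\ \mathbf A^+\equiv^R_{k,m,\Omega}\mathbf B^+.$$

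*Proof.* By [9, Theorem 3.1], the relation $\equiv^R_{k,m,\Omega}$ is equivalence in the logic $R^k_{m;\Omega}$, which has $k$ variables and rank quantifiers of arity $2m$. Every $\mathrm{IFPR}_\Omega$-formula whose rank operators bind only element variables is invariant under one of these relations [8, 12].

Over $\mathbf A^+$, we can code bounded numbers by tuples from the order. The statement that the $i$-th bit of $\mathcal I^k_{m,\Omega}(\mathbf A)$ is $1$ then becomes a formula of this kind. Each point of the order is definable with a fixed number of variables. So for suitable $k'$ and $m'$, equivalent structures $\mathbf A^+$ and $\mathbf B^+$ agree on every bit, and the first implication follows from Theorem 5.1.

For the second, represent the elements of $\mathbf A^+$ by pairs consisting of an element of $\mathbf A$ and a number. A point of the order has several representatives, but repeated rows and columns do not affect rank. This translates each $R^k_{m;\Omega}$-sentence about $\mathbf A^+$ into an $\mathrm{IFPR}_\Omega$-sentence about $\mathbf A$ with $O(k)$ element variables. Now apply Theorem 5.2. □

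## 6 Discussion

Dawar and Holm [9] proposed extracting from the invertible-map game a logical operator stronger than rank. Our results show that the fixed-point logic belonging to this game is rank logic itself. In particular, the two separations from PTIME in [14] and [6], when the latter is restricted to polynomial-time operators over a fixed set of prime fields, concern the same logic. Since the algorithm of Theorem 3.5 runs in time polynomial in $p$, Theorem 3.1 also holds uniformly for the variant of rank logic in [11] where the prime is given by a term.

Our proof makes essential use of matrices indexed by numbers. We have not determined whether the added order can be omitted from the first implication of Corollary 5.4, that is, whether the two games are already interleaved on the bare structures. By Theorems 5.1 and 5.2, this is now the question of whether number indices add to the distinguishing power of rank operators.

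We have also relied on the order of the tuple $\vec A$. It would be interesting to know whether IFPR can decide simultaneous similarity for two families of matrices that share an unordered index set. A last question is how far the rank operator can be weakened. Coefficient queries need only the solvability of linear systems, and dimension queries are the only use we make of rank. Can solvability and counting together define it?
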